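\documentclass[11pt,a4paper,reqno,oneside]{amsart}
\usepackage[left=30mm,right=30mm,bottom=25mm,top=25mm,includefoot]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\defeq}{\vcentcolon=}

\begin{document}

\title[Lipschitz constants in homotopy groups of spheres]{Polynomial growth of Lipschitz constants \\ in homotopy groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the least Lipschitz constant of a non-contractible map \(S^m \to S^n\) between unit spheres depends on \(m\).
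We prove that for the two-sphere it lies between \(\sqrt{m/2}\) and a polynomial in \(m\), for every \(m \ge 2\). For the other targets we obtain such bounds along an arithmetic progression.
The upper bound comes from a general result: every periodic family in homotopy groups, obtained by iterating a self-map of a finite complex, has representatives whose Lipschitz constants are polynomial in the dimension.
The proof uses Spanier--Whitehead duality to replace a long composition by a composition of length three.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the geometric cost of the homotopy groups of a fixed sphere in high dimensions. We measure this cost by Lipschitz constants.

A map is called {\it essential} if it is not homotopic to a constant map.
Denote by \(S^m\) the unit round sphere with its geodesic metric.
Given a closed connected Riemannian manifold \(Y\) and a class \(\alpha \in \pi_m(Y)\), let \(\|\alpha\|\) be the infimum of the Lipschitz constants of the maps \(S^m \to Y\) that represent \(\alpha\). Let\footnote{We set \(\lambda(m,n)=\infty\) if the group \(\pi_m(S^n)\) is trivial. This never happens for \(m \ge n = 2\); see~\cite{IMW16}.}
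\begin{align*}
\lambda(m,n) \defeq \min\{\|\alpha\| \mid \alpha \in \pi_m(S^n), \ \alpha \neq 0\}.
\end{align*}

Estimates for the Lipschitz constants of essential maps between spheres go back to Olivier~\cite{Oli66}; see also~\cite{Roi75,Hef82} and, for area-decreasing maps,~\cite{TW04}.
In~\cite{Gro78,Gro99}, Gromov poses the general problem of estimating \(\|\alpha\|\) in terms of the class \(\alpha\).
Much is now known when the dimensions are fixed and \(\alpha\) is a large element of infinite order (see, e.g.,~\cite{Man19,BGM24}).
That theory rests on rational homotopy and says nothing about finite groups such as \(\pi_m(S^2)\) with \(m \ge 4\).
For these groups the asymptotic parameter is the dimension, and the first questions are whether \(\lambda(m,n)\) stays bounded as \(m \to \infty\) and, if not, how fast it grows.\footnote{A question of Gromov of the same kind, on maps of non-zero degree between the unit spheres of \(\ell_\infty^n\) and \(\ell_2^n\), is answered in~\cite{CCW26}.}
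We have found no answer to them in the literature.
The lower bounds known to us that apply to all essential maps do not grow with~\(m\). On the other side, the standard constructions of essential maps in high dimensions use compositions of length proportional to \(m\), which gives an exponential upper bound.
We show that the growth is polynomial.

\begin{theorem}\label{TheoremMain}
There is an absolute constant \(C\) such that
\begin{align*}
\sqrt{m/2} \le \lambda(m,2) \le C m^{C} \qquad \text{for all } m \ge 2.
\end{align*}
More generally, \(\lambda(m,n) \ge \sqrt{m/n}\) for all \(m \ge n \ge 2\), and \(\lambda(m,n) \le C(m-n)^C\) whenever \(m > n \ge 3\) and either \(n=3\) or \(m-n \equiv 3 \pmod 4\).
\end{theorem}

The lower bound is a short application of the balancing argument of Hersch~\cite{Her70}, in the spirit of the degree theory for maps of small mean oscillation~\cite{BN95}. We know no reference for it, although it may be familiar to experts. The main work is in the upper bound, which has little to do with spheres.

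Let \(V\) be a finite connected pointed CW complex, and let \(A \colon \Sigma^q V \to V\) be a pointed map. Its {\it iterates} are the maps
\begin{align*}
A^{(t)} \defeq A \circ \Sigma^{q} A \circ \ldots \circ \Sigma^{q(t-1)} A \colon \Sigma^{qt} V \longrightarrow V.
\end{align*}
Given \(r \ge 1\) and pointed maps \(a \colon S^r \to V\) and \(b \colon V \to Y\), we refer to the classes
\begin{align}\label{PeriodicFamily}
\xi_t \defeq [\,b \circ A^{(t)} \circ \Sigma^{qt} a\,] \in \pi_{r+qt}(Y), \qquad t = 0,1,2,\ldots,
\end{align}
as a {\it periodic family}. Examples are the \(\alpha\)- and \(\mu\)-families of Adams~\cite{Ada66}, as well as the families that come from the \(v_h\)-self-maps of Hopkins and Smith~\cite{HS98}.

\begin{theorem}\label{TheoremPeriodic}
For any periodic family {\normalfont (\ref{PeriodicFamily})} with \(q \ge 1\) in a closed connected Riemannian manifold \(Y\), there is a constant \(C\) such that \(\|\xi_t\| \le C (t+1)^C\) for all \(t \ge 0\).
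\end{theorem}

The assumption \(q \ge 1\) is necessary: the iterates of a map \(S^n \to S^n\) of degree two have exponentially growing Lipschitz constants in any representatives.
When \(q \ge 1\), the suspension coordinates that have not yet been used serve as a work space.
With their help one can guess all intermediate values of a long composition and then verify all the guesses at once.
This device is standard in complexity theory, and in the form needed here it is the same as gate teleportation~\cite{GC99}.
We apply it about \(\log t\) times, each time lowering the dimension by a fixed factor. A recursion of a similar shape appears in Gromov's construction of toric hypersurfaces of polynomially bounded curvature (see~\cite{Gro22}).

We do not determine the exponent of growth of \(\lambda(m,2)\). However, the Dirac operator estimate of Llarull~\cite{Lla98} shows that for some periodic families the growth is at least linear.

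\begin{proposition}\label{PropositionMu}
The Adams \(\mu\)-family in the groups \(\pi_m(S^{16})\), where \(m = 8t+17\), satisfies \(m/16 \le \|\mu_t\| \le C m^C\) for some constant \(C\) and all \(t \ge 0\).
\end{proposition}

\section{Preliminaries}

In this section, we put metrics on smash products and state Spanier--Whitehead duality in the form that we need. From here until the end of the paper, all maps and homotopies between smash products are pointed.\footnote{We write suspension coordinates on the left, so that \(\Sigma^q V = S^q \wedge V\).}

\subsection{Smash products of metric spaces}

Given a point \(x\) of a pointed compact metric space, denote by \(|x|\) its distance to the base point.
We equip a smash product \(X_1 \wedge \ldots \wedge X_k\) of such spaces with the metric
\begin{align}\label{SmashMetric}
d(x_1 \wedge \ldots \wedge x_k, \ y_1 \wedge \ldots \wedge y_k) \defeq \min\Big\{\max_i d(x_i,y_i), \ \min_i |x_i| + \min_i |y_i| \Big\}.
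\end{align}
This is the quotient of the maximum metric on the product \(K \defeq X_1 \times \ldots \times X_k\) by the subspace \(L\) of the points that have at least one base coordinate. In particular,
\[|x_1 \wedge \ldots \wedge x_k| = \min_i |x_i|.\]
The point of this metric is that the estimate below does not involve the number of factors.

\begin{lemma}\label{SmashLemma}
Permuting and regrouping the factors of a smash product are isometries. For any pointed Lipschitz maps \(f_1,\ldots,f_k\), we have
\begin{align}\label{MaxRule}
\Lip(f_1 \wedge \ldots \wedge f_k) \le \max_i \Lip(f_i).
\end{align}
\end{lemma}
\begin{proof}
Formula (\ref{SmashMetric}) is symmetric in the factors. Suppose that the factors are split into groups, and that (\ref{SmashMetric}) is applied first inside each group and then to the groups. The second term of the outer minimum is \(N \defeq \min_i |x_i| + \min_i |y_i|\). If, inside some group, the minimum is attained at its second term, then both the resulting outer maximum and \(\max_i d(x_i,y_i)\) are at least \(N\), so both distances equal \(N\). Otherwise the outer maximum equals \(\max_i d(x_i,y_i)\). Thus regrouping preserves the distance.

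Finally, \(d(f_i(x),f_i(y)) \le \Lip(f_i)\,d(x,y)\) and \(|f_i(x)| \le \Lip(f_i)\,|x|\). Hence each of the two terms in (\ref{SmashMetric}) is multiplied by at most \(\max_i \Lip(f_i)\).
\end{proof}

By a {\it polyhedron} we mean a pointed metric space that is bi-Lipschitz homeomorphic to a compact connected Euclidean polyhedron. Every finite connected CW complex is homotopy equivalent to a polyhedron. Every closed connected Riemannian manifold is a polyhedron, since it has a smooth triangulation.

\begin{lemma}\label{Approximation}
Any map between two smash products of polyhedra is homotopic to a Lipschitz map.
\end{lemma}
\begin{proof}
Write the map as \(f \colon K/L \to K'/L'\), with products \(K\), \(K'\) and subspaces \(L\), \(L'\) as above. Let \(P\) be the polyhedron obtained from \(K'\) by attaching a cone on \(L'\), with the apex \(o\) as the base point. The map \(c \colon P \to K'/L'\) that collapses the cone is a pointed homotopy equivalence. It is Lipschitz on each simplex of \(P\), and therefore it is Lipschitz.

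Up to homotopy, \(f\) lifts along \(c\) to a map of pairs \(g \colon (K,L) \to (P,o)\). By simplicial approximation, we may take \(g\) piecewise linear. The map \(c \circ g\) is then Lipschitz on \(K\) and constant on \(L\). By (\ref{SmashMetric}), it descends to a Lipschitz map on \(K/L\).
\end{proof}

Let \(Q^1\) be the circle of length two obtained from \([-1,1]\) by identifying the endpoints, which become the base point. Let
\begin{align*}
Q^m \defeq Q^1 \wedge \ldots \wedge Q^1 = [-1,1]^m/\partial [-1,1]^m
\end{align*}
be the smash product of \(m\) such circles. It is an \(m\)-sphere, the quotient map from the cube with the \(\ell_\infty\)-metric to \(Q^m\) is \(1\)-Lipschitz, and \(Q^{m} \wedge Q^{m'} = Q^{m+m'}\) isometrically.

\begin{lemma}\label{RoundToCube}
There is a map \(\kappa_m \colon S^m \to Q^m\) of degree one with \(\Lip(\kappa_m) \le \sqrt m\).
\end{lemma}
\begin{proof}
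Let \(h \colon \R \to [-1,1]\) be the nearest point retraction. For \(x = (x_0,\ldots,x_m) \in S^m\) with \(x_0 \ge 0\), let \(\kappa_m(x)\) be the image in \(Q^m\) of the point
\[\big(h(\sqrt m\, x_1),\ldots,h(\sqrt m\, x_m)\big).\]
Send the hemisphere \(x_0 \le 0\) to the base point. If \(x_0=0\), then \(|x_i| \ge 1/\sqrt m\) for some \(i \ge 1\), so the two definitions agree on the equator. The map is \(\sqrt m\)-Lipschitz on each closed hemisphere, and hence on \(S^m\). The open cube \((-1/\sqrt m,1/\sqrt m)^m\) lies in the open unit ball, so \(\kappa_m\) is a homeomorphism over the complement of the base point. Its degree is thus \(\pm 1\), and we compose with a reflection if necessary.
\end{proof}

\subsection{Spanier--Whitehead duality}

\begin{lemma}\label{Duality}
For any polyhedron \(V\), there exist an integer \(d \ge 1\), a polyhedron \(D\), and Lipschitz maps
\begin{align*}
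\eta \colon Q^d \to D \wedge V, \qquad \varepsilon \colon V \wedge D \to Q^d
\end{align*}
such that the composition
\begin{align}\label{Zigzag}
z \colon V \wedge Q^d \xrightarrow{\ 1 \wedge \eta\ } V \wedge D \wedge V \xrightarrow{\ \varepsilon \wedge 1\ } Q^d \wedge V
\end{align}
is homotopic to the map \(\tau\) that swaps the two factors.
\end{lemma}
\begin{proof}
Every finite complex is strongly dualizable in the stable homotopy category, and its dual is a desuspension of a finite complex (see~\cite{SW55,DP80}). This provides \(d\), a finite complex \(D\), and continuous maps \(\eta\) and \(\varepsilon\) for which \(z\) is stably homotopic to \(\tau\).\footnote{If the chosen sign conventions produce \(-\tau\), we compose \(\varepsilon\) with a reflection of \(Q^d\).} Choose \(j \ge 1\) such that \(1_{Q^j} \wedge z \simeq 1_{Q^j} \wedge \tau\). Replace \(d\) by \(j+d\), the complex \(D\) by \(Q^j \wedge D\), the map \(\eta\) by \(1 \wedge \eta\), and the map \(\varepsilon\) by \(v \wedge s \wedge \delta \mapsto s \wedge \varepsilon(v \wedge \delta)\). The new composition (\ref{Zigzag}) is \(v \wedge s \wedge s' \mapsto s \wedge z(v \wedge s')\), which is homotopic to the swap. It remains to replace \(D\) by a homotopy equivalent polyhedron and to apply Lemma~\ref{Approximation} to \(\eta\) and \(\varepsilon\).
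\end{proof}

\section{A lower bound for essential maps}

Denote by \(\sigma\) the rotation invariant probability measure on \(S^m\), and by \(|df|\) the Hilbert--Schmidt norm of the differential of a map \(f\).

\begin{proposition}\label{LowerBound}
Let \(Y \subseteq \R^N\) be a closed \(n\)-dimensional submanifold with the induced Riemannian metric, and suppose that the open \(R\)-neighborhood of \(Y\) retracts onto \(Y\). Then for any \(m \ge 2\), every essential map \(f \colon S^m \to Y\) satisfies
\begin{align*}
\Lip(f) \ge R \sqrt{m/n}.
\end{align*}
\end{proposition}
\begin{proof}
We may assume that \(\Lip(f)\) is finite. Firstly, we extend \(f\) to the unit ball. For a point \(a\) of the open unit ball in \(\R^{m+1}\), consider the conformal diffeomorphism
\begin{align*}
\varphi_a \colon S^m \to S^m, \qquad \varphi_a(x) \defeq a + (1-|a|^2)\frac{x+a}{|x+a|^2},
\end{align*}
and let
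\begin{align*}
F(a) \defeq \int_{S^m} f \circ \varphi_a \, d\sigma \in \R^N.
\end{align*}
If \(a\) tends to a point \(y \in S^m\), then \(\varphi_a(x) \to y\) for every \(x \neq -y\). By dominated convergence, \(F\) extends to a continuous map on the closed ball that agrees with \(f\) on \(S^m\).

Secondly, we show that \(F\) stays close to \(Y\). Fix \(a\) and let \(g \defeq f \circ \varphi_a\). The differential of \(f\) exists almost everywhere and has rank at most \(n\), so \(|df|^2 \le n \Lip(f)^2\). The first non-zero eigenvalue of the Laplacian on \(S^m\) is \(m\), and the integral of \(|dg|^m\) is conformally invariant. Since \(g\) takes values in \(Y\), the Poincar\'e and H\"older inequalities give
\begin{align*}
\dist(F(a),Y)^2 &\le \int |g - F(a)|^2 \, d\sigma \le \frac1m \int |dg|^2 \, d\sigma \le \frac1m \Big(\int |dg|^m \, d\sigma\Big)^{2/m} \\
&= \frac1m \Big(\int |df|^m \, d\sigma\Big)^{2/m} \le \frac{n}{m} \Lip(f)^2.
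\end{align*}

Finally, if \(\Lip(f) < R\sqrt{m/n}\), then the image of \(F\) lies in the open \(R\)-neighborhood of~\(Y\). Composing \(F\) with the retraction, we extend \(f\) to a map from the ball to \(Y\). Hence \(f\) is not essential.
\end{proof}

\begin{corollary}\label{LowerBoundSpheres}
For all \(m \ge n \ge 2\), we have \(\lambda(m,n) \ge \sqrt{m/n}\).
\end{corollary}
\begin{proof}
The set \(\{x \in \R^{n+1} \mid 0<|x|<2\}\) retracts radially onto \(S^n\), so we may take \(R=1\).
\end{proof}

\section{Proof of Theorem \ref{TheoremPeriodic}}

We replace \(V\) by a polyhedron and identify \(\Sigma^j V\) with \(Q^j \wedge V\). By Lemma~\ref{Approximation}, we may assume that the three maps
\begin{align*}
A \colon Q^q \wedge V \to V, \qquad a \colon Q^r \to V, \qquad b \colon V \to Y
\end{align*}
are Lipschitz. In this notation,
\begin{align*}
A^{(t)}(u_t \wedge \ldots \wedge u_1 \wedge v) = A(u_t \wedge A(u_{t-1} \wedge \ldots \wedge A(u_1 \wedge v) \ldots)), \qquad u_j \in Q^q.
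\end{align*}
In particular, for \(1 \le k < t\), we have
\begin{align}\label{Splitting}
A^{(t)} = A^{(t-k)} \circ \big(1_{Q^{q(t-k)}} \wedge A^{(k)}\big).
\end{align}
Fix \(d\), \(D\), \(\eta\), and \(\varepsilon\) as in Lemma~\ref{Duality}, and let
\begin{align*}
\Lambda \defeq \max\{1,\Lip(\eta)\} \cdot \max\{1,\Lip(A)\} \cdot \max\{1,\Lip(\varepsilon)\}.
\end{align*}

Firstly, we prove that, after a number of suspensions proportional to \(k\), the iterate \(A^{(k)}\) has a representative whose Lipschitz constant does not depend on \(k\).

\begin{lemma}\label{ThreeLayers}
For any \(k \ge 1\) and any \(N \ge dk\), the map
\begin{align*}
1_{Q^N} \wedge A^{(k)} \colon Q^{N+qk} \wedge V \longrightarrow Q^N \wedge V
\end{align*}
is homotopic to a \(\Lambda\)-Lipschitz map.
\end{lemma}
\begin{proof}
By (\ref{MaxRule}), smashing with an identity map preserves the class of \(\Lambda\)-Lipschitz maps. Thus it is enough to treat the case \(N = dk\).

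Define a map \(T \colon Q^d \wedge Q^q \wedge V \to Q^d \wedge V\) by
\begin{align*}
T(s \wedge u \wedge v) \defeq z\big(A(u \wedge v) \wedge s\big).
\end{align*}
Since \(z \simeq \tau\), we have \(T \simeq 1_{Q^d} \wedge A\). If we write \(\eta(s) = \delta \wedge w\) with \(\delta \in D\) and \(w \in V\), then
\begin{align}\label{OneStep}
T(s \wedge u \wedge v) = \varepsilon\big(A(u \wedge v) \wedge \delta\big) \wedge w.
\end{align}
Observe that the \(V\)-coordinate \(w\) on the right-hand side is computed from \(s\) alone.

We regard \(Q^{dk}\) as a smash product of \(k\) blocks \(Q^d\). Given \(j \in \{1,2,\ldots,k\}\), let
\begin{align*}
T_j \colon Q^{dk} \wedge Q^{q(k-j+1)} \wedge V \longrightarrow Q^{dk} \wedge Q^{q(k-j)} \wedge V
\end{align*}
be the map that applies \(T\) to the \(j\)th block \(Q^d\), the last block \(Q^q\), and the factor \(V\), and that keeps all other coordinates. Applying the homotopy \(T \simeq 1_{Q^d} \wedge A\) to the same three factors, we see that \(T_j \simeq 1 \wedge A\). Therefore,
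\begin{align*}
B \defeq T_k \circ \ldots \circ T_1 \simeq 1_{Q^{dk}} \wedge A^{(k)}.
\end{align*}

It remains to estimate \(\Lip(B)\). Consider a point
\begin{align*}
x = s_1 \wedge \ldots \wedge s_k \wedge u_k \wedge \ldots \wedge u_1 \wedge v_0, \qquad s_j \in Q^d, \quad u_j \in Q^q, \quad v_0 \in V,
\end{align*}
and write \(\eta(s_j) = \delta_j \wedge v_j\). By (\ref{OneStep}), the map \(T_j\) receives the \(V\)-coordinate \(v_{j-1}\) and returns the \(V\)-coordinate \(v_j\). Hence
\begin{align}\label{ParallelFormula}
B(x) = \varepsilon\big(A(u_1 \wedge v_0) \wedge \delta_1\big) \wedge \ldots \wedge \varepsilon\big(A(u_k \wedge v_{k-1}) \wedge \delta_k\big) \wedge v_k.
\end{align}
If some \(\eta(s_j)\) or some intermediate value is the base point, then both sides of (\ref{ParallelFormula}) are the base point, so the formula holds for all \(x\). It exhibits \(B\) as the composition
\begin{align*}
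(Q^d)^{\wedge k} \wedge (Q^q)^{\wedge k} \wedge V
&\xrightarrow{\ \eta^{\wedge k} \wedge 1 \wedge 1\ } (D \wedge V)^{\wedge k} \wedge (Q^q)^{\wedge k} \wedge V
\ \cong \ (Q^q \wedge V \wedge D)^{\wedge k} \wedge V \\
&\xrightarrow{\ (A \wedge 1)^{\wedge k} \wedge 1\ } (V \wedge D)^{\wedge k} \wedge V
\xrightarrow{\ \varepsilon^{\wedge k} \wedge 1\ } (Q^d)^{\wedge k} \wedge V.
\end{align*}
Here the isomorphism is the permutation of factors that puts \(u_j\), \(v_{j-1}\), and \(\delta_j\) into the \(j\)th group and leaves \(v_k\) at the end. By Lemma~\ref{SmashLemma}, this permutation is an isometry, and the Lipschitz constants of the three arrows are at most \(\max\{1,\Lip(\eta)\}\), \(\max\{1,\Lip(A)\}\), and \(\max\{1,\Lip(\varepsilon)\}\), respectively. Thus \(\Lip(B) \le \Lambda\).
\end{proof}

Secondly, we remove the suspensions. In (\ref{Splitting}), the coordinates that will be consumed by \(A^{(t-k)}\) are exactly the spare coordinates that Lemma~\ref{ThreeLayers} asks for. Denote by \(\ell(t)\) the infimum of the Lipschitz constants of the maps \(Q^{qt} \wedge V \to V\) homotopic to \(A^{(t)}\). Let
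\begin{align*}
\theta \defeq \frac{q}{q+d} \in (0,1), \qquad \gamma \defeq \frac{\log \Lambda}{-\log(1-\theta/2)} \ge 0.
\end{align*}

\begin{lemma}\label{Recursion}
There is a constant \(C_1\) such that \(\ell(t) \le C_1 t^{\gamma}\) for all \(t \ge 1\).
\end{lemma}
\begin{proof}
Each number \(\ell(t)\) is finite, so we can choose \(C_1\) such that the inequality holds for \(t < 2/\theta\). We continue by induction on \(t\). Let \(t \ge 2/\theta\) and \(k \defeq \lfloor \theta t \rfloor\). Then
\begin{align*}
1 \le \theta t/2 \le k \le \theta t < t.
\end{align*}
The inequality \(k \le \theta t\) is equivalent to \(q(t-k) \ge dk\). By (\ref{Splitting}) and Lemma~\ref{ThreeLayers}, we have \(\ell(t) \le \Lambda\, \ell(t-k)\). Since \(t-k \le (1-\theta/2)t\) and \(\Lambda(1-\theta/2)^\gamma = 1\), we obtain
\[\ell(t) \le \Lambda\, C_1 (1-\theta/2)^\gamma\, t^\gamma = C_1 t^\gamma. \qedhere\]
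\end{proof}

Finally, we return to the round sphere. Let \(t \ge 1\) and \(m \defeq r+qt\). For any map \(A'\) homotopic to \(A^{(t)}\), the composition
\begin{align*}
S^m \xrightarrow{\ \kappa_m\ } Q^{qt} \wedge Q^r \xrightarrow{\ 1 \wedge a\ } Q^{qt} \wedge V \xrightarrow{\ A'\ } V \xrightarrow{\ b\ } Y
\end{align*}
represents \(\xi_t\). By Lemmas~\ref{SmashLemma}, \ref{RoundToCube}, and~\ref{Recursion},
\begin{align*}
\|\xi_t\| \le \Lip(b) \cdot C_1 t^{\gamma} \cdot \max\{1,\Lip(a)\} \cdot \sqrt{r+qt}.
\end{align*}
Since \(\|\xi_0\|\) is finite, Theorem~\ref{TheoremPeriodic} follows. \qed

\section{Proof of Theorem \ref{TheoremMain}}

The lower bounds are given by Corollary~\ref{LowerBoundSpheres}. For the upper bounds, we need periodic families of non-zero classes. Denote by
\[M^j(k) \defeq S^{j-1} \cup_k e^j\]
the Moore space, by \(\iota \colon S^{j-1} \to M^j(k)\) the inclusion of the bottom cell, and by \(\pi \colon M^j(k) \to S^j\) the collapse onto the top cell.

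Firstly, we treat the case \(n \ge 3\) and \(m-n \equiv 3 \pmod 4\). We use the following result of Adams~\cite[Theorem~1.7 and \S 12]{Ada66}: for large \(j\), there is a map \(A \colon \Sigma^4 M^j(3) \to M^j(3)\) such that for each \(t \ge 1\), the stable class
\[\alpha_t \defeq [\,\pi \circ A^{(t)} \circ \Sigma^{4t}\iota\,] \in \pi^s_{4t-1}\]
is non-zero. We realize this family on the three-sphere.

Let \(V \defeq M^7(3)\). This complex is \(5\)-connected and \(\dim \Sigma^4 V = 11\). By the Freudenthal theorem, the stable class of \(A\) is represented by a map \(\Sigma^4 V \to V\), which we also denote by \(A\). The group \(\pi_6(S^3)\) contains an element of order three that suspends to \(\alpha_1\) (see~\cite[Chapter~XIII]{Tod62}). It extends to a map \(b \colon V \to S^3\). The stable maps \(b\) and \(\pi \circ A\) agree on the bottom cell up to sign. Since \(\pi_4^s = 0\), they are stably homotopic up to sign. Therefore, the classes
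\begin{align*}
\xi_t = [\,b \circ A^{(t)} \circ \Sigma^{4t}\iota\,] \in \pi_{4t+6}(S^3)
\end{align*}
suspend to \(\pm\alpha_{t+1}\), and none of their suspensions vanishes.

The suspension \((\cos\phi, x \sin\phi) \mapsto (\cos\phi, f(x)\sin\phi)\) of a map \(f\) between unit spheres has Lipschitz constant at most \(\max\{1,\Lip(f)\}\). Hence, by Theorem~\ref{TheoremPeriodic},
\begin{align*}
\lambda(n+4t+3,n) \le \max\{1,\|\xi_t\|\} \le C(t+1)^C
\end{align*}
for all \(n \ge 3\) and \(t \ge 0\), where \(C\) does not depend on \(n\) or \(t\).

Secondly, we treat the case \(n=3\) with arbitrary \(m\). The next lemma is a reformulation of the known computation of the \(v_1\)-periodic homotopy groups of \(S^3\). We derive it in the Appendix.

\begin{lemma}\label{Covering}
There are finitely many periodic families in \(\pi_*(S^3)\), all with \(q \ge 1\), such that for every sufficiently large \(m\), one of them has a non-zero member in \(\pi_m(S^3)\).
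\end{lemma}

Applying Theorem~\ref{TheoremPeriodic} to these families, we obtain \(\lambda(m,3) \le C(m-3)^C\) for all sufficiently large \(m\). The groups \(\pi_m(S^3) \cong \pi_m(S^2)\) are non-trivial for all \(m \ge 3\) by~\cite{IMW16}, so the finitely many remaining values \(\lambda(m,3)\) are finite. After increasing \(C\), the inequality holds for all \(m > 3\).

Finally, the Hopf map \(S^3 \to S^2\) between the unit spheres is \(2\)-Lipschitz, and it induces an isomorphism on \(\pi_m\) for \(m \ge 3\). Thus \(\lambda(m,2) \le 2\lambda(m,3)\) for \(m \ge 3\). Since \(\lambda(2,2) = \lambda(3,3) = 1\), the proof of Theorem~\ref{TheoremMain} is complete. \qed

\section{Proof of Proposition \ref{PropositionMu}}

Firstly, we recall the family. Let \(V \defeq M^{18}(2)\), let \(b \colon V \to S^{16}\) be an extension of the suspended Hopf map \(S^{17} \to S^{16}\), and let \(A \colon \Sigma^8 V \to V\) be the Adams map. It exists on this Moore space by the Freudenthal theorem. By~\cite[Theorem~1.2 and \S 12]{Ada66}, the classes
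\begin{align*}
\mu_t \defeq [\,b \circ A^{(t)} \circ \Sigma^{8t}\iota\,] \in \pi_m(S^{16}), \qquad m = 8t+17,
\end{align*}
induce non-zero homomorphisms \(\widetilde{KO}(S^{16}) \to \widetilde{KO}(S^m) \cong \Z/2\Z\). The upper bound for \(\|\mu_t\|\) is a special case of Theorem~\ref{TheoremPeriodic}.

Secondly, we prove the lower bound by the method of~\cite{Lla98}. Let \(f\) represent \(\mu_t\). Averaging over small rotations and projecting back to \(S^{16}\), we can make \(f\) smooth while increasing \(\Lip(f)\) by an arbitrarily small amount.

Let \(E\) be a real half-spinor bundle on \(S^{16}\) with its standard connection. Its reduced class generates \(\widetilde{KO}(S^{16})\), so the reduced class of \(f^*E\) is non-zero. Recall that \(m \equiv 1 \pmod 8\). By the mod~\(2\) index theorem~\cite{AS71}, the Dirac operator \(\mathcal D\) on \(S^m\) twisted by \(f^*E\) has a non-zero kernel. On the other hand, the Lichnerowicz formula (see~\cite[\S II.8]{LM89}) reads
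\begin{align*}
\mathcal D^2 = \nabla^*\nabla + \frac{m(m-1)}{4} + \mathcal R.
\end{align*}
Let \(\nu_1,\ldots,\nu_{16}\) be the singular values of \(df\) at a point. In orthonormal frames that diagonalize \(df\), the curvature term \(\mathcal R\) is a sum, over ordered pairs \(i \neq j\), of \(\nu_i\nu_j/4\) times an isometry. Hence its norm is at most \(\frac{16 \cdot 15}{4}\Lip(f)^2\). Since the kernel of \(\mathcal D\) is non-zero, we obtain
\begin{align*}
\Lip(f)^2 \ge \frac{m(m-1)}{240} \ge \frac{m^2}{256},
\end{align*}
where the last inequality holds because \(m \ge 16\). \qed

\section{Closing remarks}

Combining Theorem~\ref{TheoremPeriodic} with Proposition~\ref{LowerBound} and an isometric embedding of \(Y\) in a Euclidean space, we see that the non-zero members of any periodic family with \(q \ge 1\) satisfy
\begin{align*}
c\, m^{1/2} \le \|\xi_t\| \le C m^{\gamma+1/2}, \qquad m = r+qt,
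\end{align*}
for some positive constants \(c\) and \(C\). The exponent \(\gamma\) is expressed through the Lipschitz constants of three fixed maps, namely \(A\), \(\eta\), and \(\varepsilon\). We have not estimated it numerically. Our upper bounds concern periodic families only, and we do not know whether all elements of \(\pi_m(S^2)\), \(m \ge 4\), admit a common polynomial bound.

The two lower bounds of this paper have different sources. Proposition~\ref{LowerBound} compares \(\Lip(f)^2\) with the first eigenvalue \(m\) of the Laplacian and applies to every essential map. Proposition~\ref{PropositionMu} compares it with the scalar curvature \(m(m-1)\) and applies only to classes detected by \(K\)-theory. We do not know which of the two reflects the behavior of \(\lambda(m,2)\).

\begin{question}
Is there a constant \(c>0\) such that \(\lambda(m,2) \ge cm\) for all \(m\)? Does the ratio \(\log\lambda(m,2)/\log m\) converge as \(m \to \infty\)?
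\end{question}

\appendix
\section{Proof of Lemma \ref{Covering}}

Firstly, we recall the definition of the \(v_1\)-periodic homotopy groups from~\cite{DM92} and~\cite[\S 2]{Dav95}. Fix a prime \(p\). For each \(e \ge 1\), there are a period \(s(e) \ge 1\), which divides \(s(e+1)\), and Adams maps
\[A_e \colon M^{j+s(e)}(p^e) \to M^j(p^e),\]
defined for large \(j\) as the suspensions of a single map. There are also suspension maps \(\rho \colon M^j(p^{e+1}) \to M^j(p^e)\) of degree \(1\) on the bottom cell and of degree \(p\) on the top cell. For large \(j\), they commute up to homotopy with the appropriate iterates of the Adams maps. By definition,
\begin{align*}
v_1^{-1}\pi_i(X;p) \defeq \colim_e \ \colim_N \ \big[M^{i+1+Ns(e)}(p^e), X\big].
\end{align*}
The inner colimit is taken along the maps \(A_e\). The outer one is taken along the maps \(\rho\), which are applied to representatives of large dimension congruent to \(i+1\) modulo \(s(e+1)\).

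We use the following published results.
\begin{enumerate}
\item The \(p\)-primary torsion of \(\pi_*(S^3)\) is annihilated by \(p^2\). This is due to James~\cite{Jam57} for \(p=2\) and to Toda~\cite{Tod56} for odd \(p\).
\item The group \(v_1^{-1}\pi_i(S^3;2)\) is non-zero for \(i \not\equiv 1,2 \pmod 8\), and the group \(v_1^{-1}\pi_i(S^3;3)\) is non-zero for \(i \equiv 1,2 \pmod 4\). This is due to Mahowald~\cite{Mah82} and Thompson~\cite{Tho90}, respectively; see also~\cite[\S 4]{Dav95}.
\end{enumerate}

Secondly, we show that a non-zero periodic class stays non-zero on the bottom cell. The argument follows~\cite{DM92}.

\begin{lemma}\label{BottomCell}
Let \(j \ge 4\), and let \(g \colon M^j(p^e) \to S^3\) be a map such that \(g \circ \iota\) is null-homotopic. Then \(g \circ \rho^2 \colon M^j(p^{e+2}) \to S^3\) is null-homotopic.
\end{lemma}
\begin{proof}
We have \(g \simeq h \circ \pi\) for some \(h \in \pi_j(S^3)\). Since \(\rho^2\) has degree \(p^2\) on the top cell, \(g \circ \rho^2 \simeq (p^2h) \circ \pi\). The group \(\pi_j(S^3)\) is finite, so by (1), the order of \(p^2h\) is prime to \(p\). Hence \(p^2h\) is divisible by \(p^{e+2}\), and its composition with \(\pi \colon M^j(p^{e+2}) \to S^j\) is null-homotopic.
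\end{proof}

\begin{lemma}\label{OneResidue}
If \(v_1^{-1}\pi_i(S^3;p) \neq 0\), then there is a periodic family with \(q = s(2)\) that has a non-zero member in \(\pi_m(S^3)\) for every sufficiently large \(m \equiv i \pmod{s(4)}\).
\end{lemma}
\begin{proof}
Represent a non-zero element \(x\) by a map \(c \colon M^j(p^e) \to S^3\) with \(e \ge 4\). Composing \(c\) with Adams maps, we may assume that \(j \equiv i+1 \pmod{s(e+2)}\), and that \(j\) is so large that all the maps above are defined and compatible for the exponents up to \(e+2\).

The class of \(c \circ \iota\) is annihilated by \(p^e\), and hence by \(p^2\). Therefore, it extends to a map \(b \colon M^j(p^2) \to S^3\). The difference of \(c\) and \(b \circ \rho^{e-2}\) vanishes on the bottom cell. By Lemma~\ref{BottomCell}, we have \(c \circ \rho^2 \simeq b \circ \rho^{e}\), so \(b\) also represents \(x\).

Consider the periodic family with \(V = M^j(p^2)\), \(A = A_2\), \(a = \iota\), and this map \(b\). Suppose that \(ts(2)\) is divisible by \(s(4)\), and let \(g \defeq b \circ A_2^{(t)}\). The dimension of the source of \(g\) is congruent to \(i+1\) modulo \(s(4)\), so both \(g\) and \(g \circ \rho^2\) represent \(x\). In particular, \(g \circ \rho^2\) is essential. By Lemma~\ref{BottomCell}, the class
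\[\xi_t = [\,g \circ \iota\,] \in \pi_{j-1+ts(2)}(S^3)\]
is non-zero. The numbers \(j-1+ts(2)\) run over all \(m \ge j-1\) with \(m \equiv i \pmod{s(4)}\).
\end{proof}

Finally, we apply Lemma~\ref{OneResidue} at the two primes. By (2), every integer \(i\) satisfies \(v_1^{-1}\pi_i(S^3;p) \neq 0\) for \(p=2\) or for \(p=3\). Let \(P\) be the product of the values of \(s(4)\) at these two primes. For each \(i \in \{1,2,\ldots,P\}\), Lemma~\ref{OneResidue} gives a periodic family with a non-zero member in \(\pi_m(S^3)\) for every sufficiently large \(m \equiv i \pmod P\). These \(P\) families are as required in Lemma~\ref{Covering}. \qed

\end{document}
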